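\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\HH}{\mathbb H}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fn}{\mathfrak n}
\newcommand{\sltwo}{\mathfrak{sl}_2}
\newcommand{\Gbound}{\partial_g}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\area}{area}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{exem}[theo]{Example}
\newtheorem{prob}{Problem}
\numberwithin{equation}{section}

\title[Minimal surfaces in symmetric spaces]{The asymptotic Plateau problem for smooth curves in symmetric spaces of arbitrary rank}
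\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study which smooth curves in the geodesic boundary of a nonpositively curved symmetric space bound minimal surfaces. A fillable curve with no arc inside a Weyl chamber must lie in one of finitely many orbits of the isometry group, and these are determined by the nilpotent orbits of its Lie algebra. For Jordan curves of constant degree we give a complete answer in every rank: such a curve is spanned by a minimal surface if and only if, at each point, its direction and the leading part of its velocity belong to an $\sltwo$-triple. It then bounds both an area-minimizing surface and a minimal disk.
\end{abstract}

\maketitle

\section{Introduction}

The asymptotic Plateau problem is well understood in negative curvature. Anderson \cite{Anderson} showed that every smooth closed curve at infinity of hyperbolic space bounds an area-minimizing surface, and the work of Bangert and Lang \cite{Bangert-Lang,Lang} covers the other symmetric spaces of rank one. Flats change the picture. Already in $\HH^2\times\RR$ there are both large families of solutions \cite{Nelli-Rosenberg} and subtle obstructions \cite{SaEarp-Toubiana,Coskunuzer}.

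Kloeckner and Mazzeo \cite{KM} treated $\HH^2\times\RR$ as a test case for a general question: which curves at infinity of a symmetric space $X$ of arbitrary rank bound minimal surfaces? They found that a fillable curve in the geodesic boundary of $\HH^2\times\RR$ consists only of Weyl chambers and arcs of the equator. They asked what happens in products of hyperbolic planes of possibly different curvatures, and in irreducible spaces, where it was not clear what should replace the equator.

There have been several advances in higher rank. Kleiner and Lang \cite{Kleiner-Lang} fill cycles in the Tits boundary when the dimension of the filling equals the rank. In certain spaces of rank two, minimal surfaces arise as Gauss maps of affine spheres \cite{Cheng-Yau} or of maximal spacelike surfaces \cite{Bonsante-Schlenker,LTW}. These constructions allow rough boundary curves, but require a global convexity or positivity condition. They are also tied to the particular space: as Sagman and \v Sari\'c observe \cite{Sagman-Saric}, the one for $\HH^2\times\HH^2$ is lost when one factor is rescaled. In arbitrary rank, Riestenberg and Smillie \cite{Riestenberg-Smillie} construct harmonic maps with positive boundary values, but these need not be conformal.

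We show here that for smooth curves the question has an algebraic answer, which is the same in all symmetric spaces. A point of a curve $\Gamma$ in the geodesic boundary determines a direction $H$ in the Lie algebra $\fg$ of the isometry group. The velocity of $\Gamma$ has a leading component $v$ for the grading of $\fg$ by $\ad H$, with $[H,v]=-\lambda v$. We call $\lambda$ the degree of $\Gamma$ at this point, and say that $\Gamma$ is \emph{balanced} there if
\[
H\in[\fg,v].
\]
Geometrically, this means that $\Gamma$ agrees to leading order with the boundary of a totally geodesic hyperbolic plane. Our main result, Theorem \ref{theo:main}, is that \emph{a smooth Jordan curve of constant degree is spanned by a minimal surface if and only if it is balanced at every point}. No global condition appears; in particular, distinct points of $\Gamma$ need not be joined by geodesics.

There are two halves to this. Theorem \ref{theo:existence} fills such a curve by an area-minimizing surface and by a minimal disk, with prescribed asymptotics. Theorem \ref{theo:obstruction} is a local obstruction, which assumes nothing about the degree of the curve or about the area, stability or topology of the surface. It shows that the role of the equator is played by finitely many orbits at infinity, those of the neutral elements of $\sltwo$-triples. For curves whose degree jumps we obtain only this necessary condition, and we say nothing about arcs lying inside a Weyl chamber.

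The convex hull arguments of rank one are not available, and we replace them in two ways. For existence, we construct a minimal end and calibrate it by a form supported in a tube of bounded radius. This adapts Lawlor's vanishing calibrations \cite{Lawlor}. For the obstruction, we show that a minimal surface follows the rays to its boundary curve up to a sublinear error. An unbalanced velocity then yields a Busemann function which violates the maximum principle. The choice of this function is modelled on the Hilbert--Mumford criterion. The component $v$ is a version of the symbol of a curve in a flag manifold used by Doubrov and Zelenko \cite{Doubrov-Zelenko}, and the condition $H\in[\fg,v]$ is familiar from the theory of prehomogeneous spaces, see e.g.\ \cite{BCGT}.

\section{Curves in the geodesic boundary}

We begin by fixing notation and defining the invariants of a curve at infinity. Background on symmetric spaces can be found in \cite{Eberlein,Borel-Ji}.

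\subsection{Notation}

Let $X=G/K$ be a simply connected symmetric space of nonpositive curvature. A Euclidean factor is allowed, and the irreducible factors may be scaled arbitrarily. We take $G$ connected and acting on the Euclidean factor by translations. Let $o$ be the base point, $\theta$ the Cartan involution and $\fg=\fk\oplus\fp$ the Cartan decomposition. The metric on $T_oX=\fp$ extends to a $G$-invariant form $\beta$ on $\fg$ such that $\langle A,B\rangle=-\beta(A,\theta B)$ is an inner product.

The geodesic compactification $\overline X=X\cup\Gbound X$ is a closed ball on which $G$ acts continuously. For $H\in\fp\setminus\{0\}$, let $\xi_H$ be the endpoint of the ray $\exp(rH)o$. Given a unit vector $H$, write $\fg_\mu$ for the eigenspaces of $\ad H$, and set
\[
\fl=\fg_0,\qquad \fn=\bigoplus_{\mu<0}\fg_\mu,\qquad N=\exp\fn .
\]
Let $L$ be the centralizer of $H$ in $G$. The stabilizer of $\xi_H$ is $P=L\exp(\theta\fn)$, and $N$ parametrizes an open subset of $G/P$. We denote the smallest and largest positive eigenvalues of $\ad H$ by $\mu_0$ and $\mu_1$.

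Fix a closed Weyl chamber in $\fp$. Each point of $\Gbound X$ equals $g\xi_H$ for a unique unit vector $H$ in this chamber, called its \emph{type}. The coset $gP$ is its \emph{flag}. The groups $N$, $L$, $P$ depend only on the open face of the chamber containing $H$. The points with type in a given open face form a \emph{stratum} of $\Gbound X$, which is the product of $G/P$ and the set of unit vectors in that face.

By a minimal surface we mean the image $\Sigma$ of a proper minimal immersion of a surface without boundary, with branch points allowed. We write $\Gbound\Sigma=\overline\Sigma\cap\Gbound X$. As in \cite{KM}, a Jordan curve $\Gamma$ is \emph{minimally fillable} if $\Gamma=\Gbound\Sigma$ for some such $\Sigma$. We say that $\Sigma$ \emph{spans} $\Gamma$ if, in addition, there is no continuous retraction $\Sigma\cup\Gamma\to\Gamma$. This holds, for instance, when $\Sigma\cup\Gamma$ is the continuous image of a compact surface whose boundary is mapped homeomorphically onto $\Gamma$.

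\subsection{Degree and symbol}

A smooth embedded curve in a stratum is \emph{admissible} if the derivative of its flag never vanishes. Every smooth embedded curve in a single $G$-orbit is admissible.

Let $g\xi_H$ be a point of an admissible curve. Translating the derivative of the flag by $g^{-1}$ gives a nonzero element of $\fg/\mathrm{Lie}(P)\cong\fn$. Let $-\lambda$ be the lowest eigenvalue for which it has a nonzero component $v\in\fg_{-\lambda}$. We call $\lambda>0$ the \emph{degree} and $v$ the \emph{symbol} of the curve in the frame $g$. A change of frame preserves $\lambda$ and changes $v$ by an element of $\Ad L$.

\begin{defi}
A nonzero $v\in\fg_{-\lambda}$ is \emph{balanced} if $H\in[\fg,v]$. A curve is balanced at a point if its symbol there is balanced.
\end{defi}

Taking graded components, we see that $v$ is balanced exactly when there is $e\in\fg_\lambda$ such that, with $h=2H/\lambda$,
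\[
[h,e]=2e,\qquad [h,v]=-2v,\qquad [e,v]=h .
\]
Thus $H$ is a positive multiple of the neutral element of an $\sltwo$-triple. A type with this property will be called a \emph{Dynkin direction}. There are only finitely many, since $h\in[\fg,\fg]$ and the eigenvalues of $\ad h$ are integers bounded by $\dim\fg$.

We say that $v$ is \emph{normal} if one can take $e=-\theta v$. In that case
\begin{equation}\label{eq:model}
(\tau,r)\longmapsto\exp(\tau v)\exp(rH)o
\end{equation}
parametrizes a totally geodesic plane $\Pi$, with metric $dr^2+\frac12|v|^2e^{2\lambda r}d\tau^2$ and curvature $-\lambda^2$.

\begin{lemm}\label{lemm:algebra}
Let $v\in\fg_{-\lambda}$ be nonzero, with $\lambda>0$.
\begin{enumerate}
\item If $v$ is balanced, its $L$-orbit is open in $\fg_{-\lambda}$ and contains a normal element.
\item Otherwise, there is a unit vector $z\in\fp\cap\fl$ such that $\langle z,H\rangle>0$ and $\exp(\RR v)$ fixes $\xi_z$.
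\end{enumerate}
\end{lemm}

\begin{proof}
In the first case, the representation theory of $\sltwo$ gives $[\fl,v]=\fg_{-\lambda}$, so the orbit is open. Every $\sltwo$-triple is $G$-conjugate to one with $e=-\theta v$ and $h\in\fp$ \cite[Theorem 9.4.1]{CM}. Since $G$-conjugate elements of $\fp$ are $K$-conjugate, we can arrange that the conjugation fixes $h$, i.e.\ lies in $L$.

In the second case, apply the Jacobson--Morozov theorem to $v$. Taking graded components and using Morozov's lemma, we obtain a triple $(e,h,v)$ with $e\in\fg_\lambda$ and $h\in\fl$. The group $L$ preserves the totally geodesic subspace $\exp(\fp\cap\fl)o$ and the parallel vector field defined on it by $H$. Our assertion is therefore invariant under $L$. Since $\ad h$ is diagonalizable over $\RR$, we may conjugate by $L$ and assume $h\in\fp$.

Now $z=H-\frac\lambda2h$ is nonzero because $v$ is not balanced, and it commutes with $e$ and $v$. Hence $\exp(\RR v)$ fixes $\xi_z$. Moreover $\langle z,h\rangle=\beta([z,e],v)=0$, so $\langle z,H\rangle=|z|^2>0$.
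\end{proof}

\subsection{Horospherical coordinates}

Let $X_L=\exp(\fp\cap\fl)o$. This is a Riemannian product $\RR\times X'$, where $\RR$ is the direction of $H$. Every $x\in X$ can be written uniquely as
\[
x=n\exp(rH+Y)o,\qquad n\in N,\quad r\in\RR,\quad Y\in\fp\cap\fl,\quad Y\perp H .
\]
We regard $n$, $r$ and $w=|Y|$ as functions on $X$. Thus $w$ is the distance to the base point in the factor $X'$. The projection $X\to X_L$ is a Riemannian submersion, whose horizontal leaves $nX_L$ are totally geodesic. We shall also use the dilations
\[
\delta_s(n)=\exp(-sH)\,n\exp(sH)
\]
of $N$, which act on $\fg_{-\mu}$ by the factor $e^{\mu s}$.

Let $\mathcal C$ be the set of $H'\in\fp\cap\fl$ such that $\ad H'$ is negative definite on $\fn$. It is an open cone containing the face of $H$.

\begin{lemm}\label{lemm:chart}
The map $(n,H',s)\mapsto n\exp(sH')o$, for $n\in N$, $H'$ a unit vector in $\mathcal C$ and $s\in(0,\infty]$, is a homeomorphism onto an open subset of $\overline X$. In particular, $x_j\to\xi_H$ if and only if $n\to1$, $r\to\infty$ and $w/r\to0$ along this sequence.
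\end{lemm}

\begin{proof}
The map is continuous, and it is injective for $s<\infty$. Suppose $n\xi_{H'}=\xi_{H''}$. Projecting the corresponding rays to $X_L$ gives $H'=H''$. Then $\exp(-sH')n\exp(sH')$ stays bounded as $s\to\infty$, which forces $n=1$. So the map is injective, and invariance of domain for manifolds with boundary shows that it is open.
\end{proof}

\section{Minimal surfaces with prescribed boundary}

In this section $\Gamma$ is a smooth Jordan curve of constant type $H$ and constant degree $\lambda$, which is balanced at every point. We parametrize it by $\gamma:\RR/\ZZ\to G\xi_H$.

\subsection{Adapted rulings}

An \emph{adapted ruling} of $\Gamma$ is a map $\Phi:\RR/\ZZ\times[0,\infty)\to X$ which, locally in $t$, has the form
\[
\Phi(t,r)=g(t)\exp(rH)o .
\]
Here $g(t)$ is smooth, $g(t)\xi_H=\gamma(t)$, and the symbol in the frame $g(t)$ is a fixed normal element $v$.

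Such rulings exist. Indeed, the pairs $(t,g)$ with $g\in KL$ and $g\xi_H=\gamma(t)$ form a principal $L$-bundle over $\RR/\ZZ$. By Lemma \ref{lemm:algebra} and connectedness, the symbol maps this bundle to a single open orbit $L\cdot v$, with $v$ normal. The pairs with symbol $v$ thus form a principal bundle under the stabilizer $Z$ of $v$ in $L$. This group is the centralizer of a $\theta$-stable copy of $\sltwo$, so $Z/(Z\cap K)$ is contractible by the polar decomposition. The quotient of our bundle by $Z\cap K$ therefore has a smooth section. As $Z\cap K$ fixes the ray $\exp(rH)o$, any section defines an adapted ruling.

\begin{theo}\label{theo:existence}
For every adapted ruling $\Phi$ of $\Gamma$, there are an area-minimizing surface and a minimal disk, each of which spans $\Gamma$ and has the following behavior at infinity. Outside a compact set it is an embedded annulus, which is a normal graph over the image of $\Phi$, and the graph function tends to zero with all its derivatives.
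\end{theo}

Area-minimizing is meant in the sense of integral currents. When $Z$ is noncompact, the choice of $\Phi$ provides an infinite-dimensional family of solutions. In $\HH^2\times\RR$ this choice is a height function on $\partial\HH^2$, the boundary datum of the vertical graphs of \cite{Nelli-Rosenberg}.

The proof occupies the rest of this section.

\subsection{A minimal end}

The components of $g^{-1}g'-v$ lie in eigenspaces $\fg_\mu$ with $\mu>-\lambda$. Hence for some $\nu\in(0,\lambda)$, the frame $g(t)\exp(rH)$ has Maurer--Cartan form
\[
H\,dr+\big(v+O(e^{-2\nu r})\big)e^{\lambda r}dt,
\]
and the error has the same bound after applying $\partial_r$ and $\partial_t$ any number of times. It follows that the maps
\begin{equation}\label{eq:charts}
(\tau,r)\longmapsto\exp(-r_0H)g(t_0)^{-1}\,\Phi(t_0+e^{-\lambda r_0}\tau,\,r_0+r)
\end{equation}
differ from \eqref{eq:model} by $O(e^{-2\nu r_0})$, in every $\mathcal C^k$ norm on bounded sets. For large $b$, the restriction of $\Phi$ to $\{r\geq b\}$ is thus an immersed annulus $E_0$ with uniformly bounded geometry. Its second fundamental form is $O(e^{-2\nu r})$ with all derivatives, and $|\nabla r|\to1$, $\Delta r\to\lambda$ on $E_0$. Note also that $d(o,\Phi(t,r))=r+O(1)$, and that $\Phi$ extends continuously by $\Phi(t,\infty)=\gamma(t)$.

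\begin{lemm}\label{lemm:end}
For large $b$ there is a normal field $u$ on $E_0$, which is $O(e^{-\nu r})$ with all derivatives, such that $E=\exp(u)$ is minimal.
\end{lemm}

\begin{proof}
Let $\|u\|_k$ be the $\mathcal C^{k,1/2}$ norm of $e^{\nu r}u$. Transport the mean curvature vector of $\exp(u)$ back to $E_0$ and project it to the normal bundle. For small $u$ the result vanishes only if $\exp(u)$ is minimal, and it has the form
\[
\mathcal M(u)=\mathcal M(0)+Ju+Q(u),\qquad J=\Delta^\perp+\mathcal R .
\]
Here $\mathcal R$ is the curvature term of the Jacobi operator, which is symmetric and nonpositive. The remainder $Q$ contains the nonlinear terms and the linear terms involving the second fundamental form. So $\|\mathcal M(0)\|_0\leq Ce^{-\nu b}$, $Q(0)=0$, and $Q$ has Lipschitz constant at most $Ce^{-\nu b}$ on the ball $\|u\|_2\leq1$, with $C$ independent of $b$.

The Dirichlet problem $Ju=f$ with zero boundary values is uniquely solvable on each $\{b\leq r\leq R\}$. Kato's inequality gives $\Delta|u|\geq-|f|$ where $u\neq0$. Since $\nu<\lambda$, we have $\Delta e^{-\nu r}\leq-ce^{-\nu r}$ with $c>0$. By the maximum principle, $|u|\leq C\|f\|_0e^{-\nu r}$. Letting $R\to\infty$ and using Schauder estimates, we obtain a solution on $E_0$ with $\|u\|_2\leq C\|f\|_0$. It is the only decaying solution vanishing at $r=b$, again by the maximum principle.

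For large $b$, the map $u\mapsto-J^{-1}(\mathcal M(0)+Q(u))$ is therefore a contraction of the unit ball. Its fixed point is the required field, and elliptic regularity bounds the higher derivatives.
\end{proof}

We use $(t,r)$ as coordinates on $E$. In the charts \eqref{eq:charts}, $E$ also converges smoothly to $\Pi$.

\begin{lemm}\label{lemm:tube}
Given $\rho>0$, we can increase $b$ so that the normal exponential map of $E\cap\{r>b\}$ is an embedding on vectors of length less than $2\rho$.
\end{lemm}

\begin{proof}
The normal exponential map of $\Pi$ is a diffeomorphism onto $X$. It is therefore enough to show that two divergent sequences $\Phi(t_j,r_j)$, $\Phi(t_j',r_j')$ at bounded distance lie in a bounded part of the same chart \eqref{eq:charts}.

Clearly $r_j-r_j'$ is bounded. The two sequences have the same limit points in $\Gbound X$, so $t_j-t_j'\to0$ because $\gamma$ is injective. The function $D_j(r)=d(\Phi(t_j,r),\Phi(t_j',r))$ is convex, hence uniformly bounded on $[0,r_j]$.

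Suppose that $e^{\lambda r_j}|t_j-t_j'|\to\infty$ along a subsequence. For fixed $\tau>0$, define $s_j$ by $e^{\lambda s_j}|t_j-t_j'|=\tau$. Then $s_j\to\infty$ and $s_j<r_j$ for large $j$, and $D_j(s_j)\to d(o,\exp(\tau v)o)$. For large $\tau$ this contradicts the bound on $D_j$.
\end{proof}

\subsection{Calibrations}

The area form of $E$ is $dA=\omega(t,r)\,dr\wedge dt$, where $\omega$ is comparable to $e^{\lambda r}$ and $|dt|$ to $e^{-\lambda r}$. For a smooth function $\psi(r)$ with values in $[0,1]$ and support in $[b+1,\infty)$, set
\[
\alpha_\psi=\Big(\int_b^r\psi(s)\,\omega(t,s)\,ds\Big)dt .
\]
Then $d\alpha_\psi=\psi\,dA$ and $|\alpha_\psi|\leq a$, with $a$ independent of $\psi$ and of large $b$. This bound is where the negative curvature of the model plane enters.

Put $\rho=16a$. Increase $b$ so that Lemma \ref{lemm:tube} holds and the principal curvatures of $E$ in all normal directions are at most $1/(4\rho)$ in absolute value. On the resulting tube, let $\pi$ be the normal projection to $E$, and let $f$ be the square of the normal distance divided by $\rho^2$. Choose a smooth $\chi:[0,\infty)\to[0,1]$ with
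\[
\chi(0)=1,\qquad \chi(f)\leq\max(1-f,0),\qquad|\chi'|\leq2 .
\]
Extension by zero defines a smooth exact form on $X$,
\[
\Omega_\psi=d\big(\chi(f)\,\pi^*\alpha_\psi\big),
\]
which restricts to $\psi\,dA$ on $E$.

\begin{prop}\label{prop:calibration}
The form $\Omega_\psi$ vanishes outside $\{f\leq1\}$, and satisfies $|\Omega_\psi|\leq1-f/4$ on this set.
\end{prop}

\begin{proof}
Consider a point at distance $D=\rho\sqrt f$ along a normal geodesic. Since $E$ is minimal, its second fundamental form in this normal direction is $y\mapsto k|y|^2\cos2\phi$, in suitable polar coordinates on the tangent plane, where $0\leq Dk\leq\sqrt f/4$.

A vector $V$ at our point is the value at time $D$ of an $E$-Jacobi field with initial value $y=d\pi(V)$. The length of a Jacobi field in $X$ is convex, so
\[
|V|\geq|y|(1-Dk\cos2\phi).
\]
Hence $\|d\pi\|\leq2$, and $d\pi$ maps the unit ball into a region whose area, divided by that of the unit disk, is the mean value of $(1-Dk\cos2\phi)^{-2}$. This mean value is $(1-D^2k^2)^{-3/2}$. Therefore
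\[
|\pi^*dA|^2\leq(1-f/16)^{-3}\leq1+f/4 .
\]
Now $\Omega_\psi=\chi'(f)\,df\wedge\pi^*\alpha_\psi+\chi(f)\,\pi^*(\psi\,dA)$. The two terms are orthogonal because $d\pi(\nabla f)=0$. As $|df|=2\sqrt f/\rho$, we get
\[
|\Omega_\psi|^2\leq\frac{64a^2}{\rho^2}f+(1-f)(1+f/4)\leq1-f/2 .\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{theo:existence}}

Let $\Sigma_R$ solve the Plateau problem for the curve $E\cap\{r=R\}$, either among integral currents \cite{Simon} or among disks \cite{Morrey}. We treat both cases together until the last step. Let $\Sigma_R'$ be the disk formed by $E\cap\{b+1\leq r\leq R\}$ and a fixed disk filling the inner boundary. We write $S$ for the oriented tangent plane of a surface.

\smallskip\noindent\emph{Area bounds.}
For $k\geq b+1$, let $\Omega_k=\Omega_\psi$, where $\psi=0$ for $r\leq k$ and $\psi=1$ for $r\geq k+1$. This form is exact, and it calibrates $E$ for $r\geq k+1$. Hence
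\begin{equation}\label{eq:defect}
\int_{\Sigma_R}\big(1-\Omega_k(S)\big)\leq\int_{\Sigma_R'}\big(1-\Omega_k(S)\big)\leq C_k,
\end{equation}
with $C_k$ independent of $R$. The integrand is nonnegative, and equals $1$ on the ball of radius $k-C$ about $o$. So the areas of the $\Sigma_R$ are locally uniformly bounded.

Pass to a subsequence which converges as measures on the bundle of oriented $2$-planes. The limit $V$ defines a stationary integral varifold \cite{Allard}, with support $\Sigma$, and a current $T$ without boundary. With $\Omega=\Omega_{b+1}$, we have
\begin{equation}\label{eq:limitdefect}
\int\big(1-\Omega(S)\big)\,dV<\infty .
\end{equation}
By Proposition \ref{prop:calibration}, $V$ has finite mass outside the $\epsilon$-neighborhood of $E$, for every $\epsilon>0$. By the monotonicity formula, every ball of radius $\epsilon$ centered on $\Sigma$ carries a definite mass. Thus $d(x,E)\to0$ as $x\to\infty$ in $\Sigma$.

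\smallskip\noindent\emph{The limit covers $E$ once.}
By the constancy theorem, $\pi_\#T$ is a constant multiple $m$ of $E$ where $r$ is large. Let $\tilde\chi$ equal $1$ on $[0,1/4]$ and $0$ on $[1,\infty)$, and let $\psi$ be a translate of a fixed bump function, supported in $[k,k+1]$. Consider the exact form
\[
d\big(\tilde\chi(f)\pi^*\alpha_\psi\big)=\tilde\chi(f)\,\pi^*(\psi\,dA)+\tilde\chi'(f)\,df\wedge\pi^*\alpha_\psi .
\]
For large $k$ and $R>k+1$, its integral over $\Sigma_R'$, and hence over $\Sigma_R$, is $\int_E\psi\,dA$. The last term is bounded independently of $k$. It is supported in $\{1/4\leq f\leq1\}$, where $\Sigma_R$ has area at most $16C_{b+1}$ by \eqref{eq:defect}. Letting $R\to\infty$, we find that $(m-1)\int_E\psi\,dA$ is bounded independently of $k$. Since this integral tends to infinity with $k$, we have $m=1$.

\smallskip\noindent\emph{Regularity at infinity.}
Along $\Sigma$ we have $f\to0$, so $|\Omega-\pi^*dA|\to0$. Let $D\subset E$ be a disk of fixed radius which moves off to infinity. Integrate the identity
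\[
1=\big(1-\Omega(S)\big)+\pi^*dA(S)+o(1)
\]
over $\pi^{-1}(D)$. Using \eqref{eq:limitdefect} and $m=1$, we find that the mass of $V$ in $\pi^{-1}(D)$ is $\area(D)+o(1)$.

The density ratios of $V$ at a small fixed scale are therefore close to $1$ near infinity, and Allard's regularity theorem \cite{Allard} applies. As the distance to $E$ tends to zero, $V$ is, outside a compact set, a smooth graph of multiplicity one over $E$, and the graph function tends to zero with all derivatives. In particular $\Gbound\Sigma=\Gamma$.

\smallskip\noindent\emph{The compact part.}
If the $\Sigma_R$ are minimizing currents, then so is $T$, and its associated varifold is $V$ \cite{Simon}. Two-dimensional minimizing currents are branched minimal surfaces \cite{Chang,DSS}. So $\Sigma$ is a minimal surface of finite topology with one annular end, and it spans $\Gamma$.

Suppose instead that the $\Sigma_R$ are disks. Take $k$ large and a band $\{|r-k|\leq C'\}$ over which $V$ is a graph. By Allard's theorem, the part of $\Sigma_R$ over this band is, for large $R$, a smoothly converging graph of multiplicity one. Its preimage in the parameter disk is an annulus, and the circle $r=k$ in this annulus bounds a subdisk. By convexity of balls, this subdisk is mapped into the ball of radius $k+C$ about $o$. If $C'$ was chosen large enough, it therefore lies on the side $r<k$ of the circle.

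These subdisks have least area and their boundary curves converge smoothly. By the Courant--Lebesgue lemma, after conformal reparametrization a subsequence converges to a branched minimal disk, uniformly up to the boundary and smoothly inside. By Hurwitz's theorem, the limit maps a collar of its boundary diffeomorphically onto a collar in the graph. Attaching the part of the graph where $r\geq k$ gives the required minimal disk. \qed

\section{Restrictions on the boundary of a minimal surface}

We now turn to the converse. The following result extends the restriction found by Kloeckner and Mazzeo for curves in the geodesic boundary of $\HH^2\times\RR$.

\begin{theo}\label{theo:obstruction}
Let $\Sigma\subset X$ be a minimal surface and $\gamma$ an admissible open arc. Suppose that $\Gbound\Sigma$ coincides with $\gamma$ in a neighborhood of each point of $\gamma$. Then $\gamma$ has constant type, this type is a Dynkin direction, and $\gamma$ is balanced on a dense open set.
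\end{theo}

The main difficulty is that convergence in $\overline X$ is weak information. A priori, $\Sigma$ could stay at linear distance from all the rays joining $o$ to $\gamma$. We first rule this out.

\subsection{Barriers}

For a $2$-plane $S$, let $\Delta_SF$ denote the trace of $\Hess F$ on $S$. We use only two properties of $\Sigma$. It is closed, and $F|_\Sigma$ cannot have a local maximum at a point where $\Delta_SF>0$ for all $S$. (At branch points this follows from the strong maximum principle.) Theorem \ref{theo:obstruction} thus also holds for properly immersed minimal submanifolds of any dimension at least two.

Our first barrier is the function
\[
q=r+3w^2/r .
\]

\begin{lemm}\label{lemm:q}
Where $r$ is large and $w/r$ is small, we have for every $2$-plane $S$
\[
|\nabla q|^2\leq2,\qquad\Delta_Sq\geq5/q,\qquad\Delta_S(-1/q)\geq q^{-3}.
\]
\end{lemm}

\begin{proof}
Let $\epsilon=w/r$. Then $\nabla q=\nabla r+O(\epsilon)$, which gives the first inequality. As $q$ is $N$-invariant and the horizontal leaves are totally geodesic, $\Hess q$ has no terms mixing horizontal and vertical directions.

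On $X'$, the Hessian of $w^2$ is at least twice the metric. For a horizontal vector $W=(a,U)$ tangent to $\RR\times X'$, this gives
\[
\Hess q(W,W)\geq\frac6r\big(|U|-\epsilon|a|\big)^2\geq\frac6r\big(|W|^2-dr(W)^2-\epsilon|W|^2\big).
\]

For the vertical directions, move the point to $o$ by an element of $NL$, so that the gradient becomes a vector $H'=H+O(\epsilon)$ in $\fp\cap\fl$. A vertical vector $W$ is the value of a Killing field $A\in\fn$ preserving the function. So $\Hess q(W,W)$ is half the derivative of the squared length of this field in the direction $H'$, that is,
\[
\Hess q(W,W)=-\frac{\langle[H',A],A\rangle}{|A|^2}\,|W|^2\geq(\mu_0-C\epsilon)|W|^2\geq\frac6r|W|^2 .
\]
Taking traces, $\Delta_Sq\geq6(1-2\epsilon)/r\geq5/q$. The last inequality follows from the first two.
\end{proof}

Let $B=\{\exp A:A\in\fn,\ |A|\leq1\}$. Fix a smooth $\varphi:N\to[0,1]$ which equals $1$ near the identity and is supported in the interior of $B$. For $m\in N$ and $s\in\RR$, define a function on $X$ by
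\[
\varphi_{m,s}(x)=\varphi\big(\delta_s(m^{-1}n(x))\big).
\]

\begin{lemm}\label{lemm:phi}
There is a constant $C$, independent of $m$ and $s$, such that
\[
|\Hess\varphi_{m,s}|\leq Ce^{-\mu_0(r-s)+Cw}
\]
wherever the exponent is negative.
\end{lemm}

\begin{proof}
Write $x=n\ell o$ with $\ell=\exp(rH+Y)$. For $x'$ near $o$,
\[
\varphi_{m,s}(n\ell x')=\varphi\big(n_0\exp(\Lambda\log n(x'))\big),
\]
where $n_0=\delta_s(m^{-1}n)$ and $\Lambda$ is the restriction of $\Ad\exp((r-s)H+Y)$ to $\fn$. We have $\|\Lambda\|\leq e^{-\mu_0(r-s)+Cw}\leq1$. The first two derivatives in $x'$ at $o$ are thus $O(\|\Lambda\|)$, uniformly in $n_0$ since $\varphi$ has compact support.
\end{proof}

\subsection{Following the rays}

Until the end of the proof of Proposition \ref{prop:key}, we make the following assumption. There are a smooth embedded arc $m(t)$ in $N$ and a continuous family of unit vectors $H(t)$ in the face of $H$, defined on a compact interval around $0$, such that $m(0)=1$, $H(0)=H$, and
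\begin{equation}\label{eq:setting}
\Gbound\Sigma\subset\{m(t)\xi_{H(t)}\}\quad\text{in a neighborhood of }\xi_H .
\end{equation}
Fix $\epsilon_0>0$ so small that, for $|Y|\leq\epsilon_0$ and $n$ near $1$, we have $H+Y\in\mathcal C$ and $n\xi_{H+Y}$ lies in this neighborhood. Set $\Sigma_0=\Sigma\cap\{w\leq\epsilon_0r\}$. By Lemma \ref{lemm:chart},
\begin{equation}\label{eq:narrow}
w/r\to0\quad\text{along any sequence in $\Sigma_0$ with $r\to\infty$ and $n\to1$.}
\end{equation}

Let $x_j\to\xi_H$ and $r_j=r(x_j)$. We say that $x_j$ \emph{follows} a sequence $t_j\to0$ if there are numbers $s_j$ with $s_j/r_j\to1$ such that $\delta_{s_j}(m(t_j)^{-1}n(x_j))$ is bounded. In that case $n(x_j)\exp(s_jH)o$ and $m(t_j)\exp(s_jH)o$ are a bounded distance apart, so
\begin{equation}\label{eq:sublinear}
d\big(x_j,\,m(t_j)\exp(r_jH)o\big)=o(r_j).
\end{equation}

\begin{lemm}\label{lemm:follow}
Every sequence $x_j\in\Sigma$ converging to $\xi_H$ follows some sequence $t_j$.
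\end{lemm}

\begin{proof}
Fix $\eta\in(0,1/4)$, and put $n_j=n(x_j)$ and $s_j=(1-2\eta)r_j$. We claim that for large $j$ the arc $m$ meets $n_j\delta_{-s_j}(B)$. These sets shrink to the identity, so the lemma follows from the claim by letting $\eta\to0$ slowly.

Suppose the claim fails for a large $j$. Then
\[
D_j=\{x\in\Sigma_0:\ r\geq(1-\eta)r_j,\ n(x)\in n_j\delta_{-s_j}(B)\}
\]
has no limit point at infinity, by \eqref{eq:setting} and Lemma \ref{lemm:chart}, so it is compact. By \eqref{eq:narrow}, $\sup_{D_j}w/r\to0$. Consider
\[
F=\varphi_{n_j,s_j}-(1-\eta/2)\,r_j/q .
\]
We have $F(x_j)\geq\eta/2$. At a point of $D_j$ where $F>0$, the first term is nonzero and $q>(1-\eta/2)r_j$, so all the inequalities defining $D_j$ are strict. The maximum of $F$ on $D_j$ is therefore a local maximum on $\Sigma$.

On the other hand, $r-s_j\geq\eta r$ on $D_j$. Lemmas \ref{lemm:q} and \ref{lemm:phi} then give
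\[
\Delta_SF\geq q^{-3}-Ce^{-\mu_0\eta r/2}>0
\]
for large $j$, which is a contradiction.
\end{proof}

\subsection{Unbalanced symbols}

Assume in addition that, for all $t$,
\begin{equation}\label{eq:degree}
m^{-1}m'(t)\in v(t)+\bigoplus_{\mu>-\lambda}\fg_\mu,\qquad v(t)\in\fg_{-\lambda},\qquad v(0)\neq0 .
\end{equation}
The curve $\tau\mapsto\delta_s(m(t)^{-1}m(t+e^{-\lambda s}\tau))$ starts at the identity, and its logarithmic derivative is $v(t)+O(e^{-\nu s})$ for some $\nu>0$. Hence, for bounded $\tau$ and uniformly for $t$ near $0$,
\begin{equation}\label{eq:blowup}
\delta_s\big(m(t)^{-1}m(t+e^{-\lambda s}\tau)\big)=\exp(\tau v(t))\exp\big(O(e^{-\nu s})\big).
\end{equation}
It follows that if $t_j,t_j'\to0$ and $s_j\to\infty$, then
\begin{equation}\label{eq:bounded}
\delta_{s_j}\big(m(t_j)^{-1}m(t_j')\big)\text{ is bounded}\iff e^{\lambda s_j}(t_j'-t_j)\text{ is bounded}.
\end{equation}
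One implication is immediate. For the other, suppose $e^{\lambda s_j}|t_j'-t_j|\to\infty$, and define $s_j'$ by $e^{\lambda s_j'}|t_j'-t_j|=1$. By \eqref{eq:blowup}, the dilate by $\delta_{s_j'}$ stays away from the identity. Since $s_j-s_j'\to\infty$, the dilate by $\delta_{s_j}$ is unbounded.

\begin{prop}\label{prop:key}
Suppose that $x_j\in\Sigma$ converges to $\xi_H$ and follows $t_j$. Then there cannot exist $c>0$ and unit vectors $z_j\in\fp\cap\fl$ such that $\langle z_j,H\rangle\geq c$ and $\exp(\RR v(t_j))$ fixes $\xi_{z_j}$ for all $j$.
\end{prop}

\begin{proof}
Suppose they exist, and set $c_j=\langle z_j,H\rangle$. Let $b_j$ be the Busemann function of $m(t_j)\xi_{z_j}$ which vanishes at $m(t_j)o$. It is smooth and convex.

An isometry fixing a point at infinity shifts its Busemann functions by a constant, and this constant is bounded by the displacement of any point. The displacement of $\exp(-rH)o$ under $\exp(\tau v(t_j))$ tends to $0$ as $r\to\infty$, so here the constant vanishes. Since $z_j$ and $H$ are tangent to a common flat, we obtain
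\begin{equation}\label{eq:busemann}
b_j\big(m(t_j)\exp(\tau v(t_j))\exp(rH)o\big)=-c_jr\qquad\text{for all }\tau,r .
\end{equation}

Fix $\eta\in(0,1/4)$ with $3\eta\mu_1\leq(1-2\eta)\nu$. Put $\sigma_j=(1-2\eta)r_j$, and consider the compact sets
\[
D_j=\{x\in\Sigma_0:\ |r-r_j|\leq\eta r_j,\ \delta_{\sigma_j}(m(t_j)^{-1}n(x))\in B\}.
\]
Again $\sup_{D_j}w/r\to0$ by \eqref{eq:narrow}. We claim that
\begin{equation}\label{eq:flat}
\sup_{D_j}|b_j+c_jq|=o(r_j).
\end{equation}

Take any $x_j'\in D_j$ and put $r_j'=r(x_j')$. This sequence converges to $\xi_H$, so by Lemma \ref{lemm:follow} it follows some $t_j'$. The scales at which it does so are $(1+o(1))r_j'$, and thus eventually exceed $\sigma_j$. Hence $\delta_{\sigma_j}(m(t_j)^{-1}m(t_j'))$ is bounded. By \eqref{eq:bounded} and \eqref{eq:blowup}, there are $\tau_j\in\RR$ and $A_j\in\fn$ with $|A_j|\leq Ce^{-\nu\sigma_j}$ such that
\[
m(t_j')\exp(r_j'H)=m(t_j)\exp(\tau_jv(t_j))\exp(r_j'H)\;\delta_{r_j'-\sigma_j}(\exp A_j).
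\]
As $0\leq r_j'-\sigma_j\leq3\eta r_j$, our choice of $\eta$ makes the last factor bounded. Combining \eqref{eq:busemann} with \eqref{eq:sublinear} for $x_j'$ gives $b_j(x_j')=-c_jr_j'+o(r_j)$. Since $q=r+o(r)$ on $D_j$, this proves \eqref{eq:flat}.

Now consider
\[
F=b_j+c_jq-\frac c6\,\frac{(q-r_j)^2}{r_j}+r_j\big(\varphi_{m(t_j),\sigma_j}-1\big).
\]
Since $x_j$ follows $t_j$, we have $\delta_{\sigma_j}(m(t_j)^{-1}n(x_j))\to1$. So for large $j$, $x_j$ lies in $D_j$ and $F(x_j)=o(r_j)$. On the boundary of $D_j$ in $\Sigma$, either $|r-r_j|=\eta r_j$ or $\varphi_{m(t_j),\sigma_j}=0$, and there
\[
F\leq-\tfrac c6\eta^2r_j+o(r_j)
\]
by \eqref{eq:flat}. Thus $F|_\Sigma$ has a local maximum in $D_j$.

However, $|q-r_j|\leq r_j/2$ on $D_j$, so Lemma \ref{lemm:q} gives
\[
\Delta_S\frac{(q-r_j)^2}{r_j}\leq\frac4{r_j}+\Delta_Sq\leq3\Delta_Sq .
\]
Using the convexity of $b_j$ and Lemma \ref{lemm:phi}, we conclude that
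\[
\Delta_SF\geq\frac{5c}{2q}-Cr_je^{-\mu_0\eta r_j/2}>0
\]
on $D_j$ for large $j$. This contradicts the maximum principle.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:obstruction}]
We first show that the balanced points are dense. If not, there is an interval on which $\gamma$ is nowhere balanced. After shrinking it and applying an isometry, we can write $\gamma(t)=m(t)\xi_{H(t)}$, with $m$ an embedded arc in $N$.

Decompose $\fn$ into joint eigenspaces for the face containing the $H(t)$, and call the corresponding linear forms weights. Shrink the interval so that the set of weights occurring in $m^{-1}m'(t)$ is constant; this is so near a point where their number is largest. Shrink it again so that the subset of these weights which are lowest at $H(t)$ is constant; this is so near a point where that subset is smallest. The symbol $v(t)$ in the frame $m(t)$ is now smooth, and \eqref{eq:degree} holds with respect to $H(t_0)$, for any $t_0$ in the interval.

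For $k\geq1$, let $I_k$ be the set of $t$ for which some unit vector $z\in\fp\cap\fl$ satisfies $\langle z,H(t)\rangle\geq1/k$ and has $\xi_z$ fixed by $\exp(\RR v(t))$. These sets are closed, and they cover the interval by Lemma \ref{lemm:algebra}. By Baire's theorem, some $I_k$ has an interior point $t_0$. After a translation we may assume $t_0=0$ and $m(0)=1$, and we set $H=H(0)$.

Choose $x_j\in\Sigma$ converging to $\xi_H$. By Lemma \ref{lemm:follow}, it follows some $t_j\to0$. For large $j$ we have $t_j\in I_k$, and the corresponding vectors satisfy $\langle z_j,H\rangle\geq1/(2k)$. This contradicts Proposition \ref{prop:key}.

So the type of $\gamma$ is a Dynkin direction on a dense set. It is continuous and there are finitely many such directions, hence it is constant. Finally, the degree is locally constant on a dense open set, and there the balanced points form an open subset by Lemma \ref{lemm:algebra}.
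\end{proof}

\section{Minimally fillable curves}

\subsection{Classification}

We first record what Theorem \ref{theo:obstruction} says about curves which are not assumed to lie in one stratum. Smoothness here refers to the identification of $\Gbound X$ with the unit sphere of $\fp$.

\begin{coro}\label{coro:finite}
Let $\Gamma$ be a smooth Jordan curve in $\Gbound X$ with no arc contained in a Weyl chamber. If $\Gamma$ is minimally fillable, then it lies in the orbit $G\xi_H$ of one of the finitely many Dynkin directions $H$.
\end{coro}

\begin{proof}
The strata are finitely many locally closed submanifolds, so every arc of $\Gamma$ has a subarc in one stratum. The flag is not constant on this subarc, so it contains an admissible arc. By Theorem \ref{theo:obstruction}, the type is a Dynkin direction on a dense subset of $\Gamma$, and it is constant by continuity.
\end{proof}

It is therefore enough to consider curves in a single orbit.

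\begin{theo}\label{theo:main}
Let $X$ be a simply connected symmetric space of nonpositive curvature, and let $\Gamma$ be a smooth Jordan curve of constant degree in a $G$-orbit of $\Gbound X$. The following are equivalent:
\begin{enumerate}
\item\label{enum:span} $\Gamma$ is spanned by a minimal surface;
\item\label{enum:min} $\Gamma$ is spanned by an area-minimizing surface;
\item\label{enum:disk} $\Gamma$ is spanned by a minimal disk;
\item\label{enum:bal} $\Gamma$ is balanced at every point.
\end{enumerate}
\end{theo}

\begin{proof}
By Theorem \ref{theo:existence}, \eqref{enum:bal} implies \eqref{enum:min} and \eqref{enum:disk}, and each of these implies \eqref{enum:span}.

Suppose then that $\Sigma$ spans $\Gamma$. Parametrize $\Gamma$ by $\gamma:\RR/\ZZ\to G\xi_H$, and normalize so that a given point of $\Gamma$ is $\gamma(0)=\xi_H$. Near $0$ write $\gamma(t)=m(t)\xi_H$. Then \eqref{eq:setting} and \eqref{eq:degree} hold. By Lemma \ref{lemm:algebra} and Proposition \ref{prop:key}, to show that $v=v(0)$ is balanced it suffices to find a sequence in $\Sigma$ which follows the constant sequence $0$.

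The function $t\mapsto\langle\log m(t),v\rangle$ has derivative $|v|^2$ at $0$. On a closed neighborhood of $\xi_H$ in $\Sigma\cup\Gamma$ we can therefore define $p(x)=\gamma(t)$, where $t$ is the small solution of
\[
\langle\log m(t),v\rangle=\langle\log n(x),v\rangle .
\]
This map is continuous by Lemma \ref{lemm:chart}, and it is the identity at points of $\Gamma$. Since a circle is an absolute neighborhood retract, $p$ extends to a retraction onto $\Gamma$ of a neighborhood of $\Gamma$ in $\Sigma\cup\Gamma$.

Suppose that $p$ omitted the value $\xi_H$ on $\Sigma$ outside a compact set. We could write $p=\gamma\circ u$ there, with $u$ continuous and valued in $(0,1)$. Multiplying $u$ by a cutoff function equal to $1$ near infinity would produce a retraction of all of $\Sigma\cup\Gamma$ onto $\Gamma$. Hence there is a divergent sequence $x_j\in\Sigma$ with $p(x_j)=\xi_H$. It converges to $\xi_H$, and $\langle\log n(x_j),v\rangle=0$ for large $j$.

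By Lemma \ref{lemm:follow}, $n(x_j)=m(t_j)\exp A_j$, where $t_j\to0$ and $\delta_{s_j}(\exp A_j)$ is bounded for some $s_j$ with $s_j/r(x_j)\to1$. In particular $A_j\to0$ and $\langle A_j,v\rangle=O(e^{-\lambda s_j})$. The Campbell--Hausdorff formula gives
\[
0=\langle\log n(x_j),v\rangle=|v|^2t_j+o(|t_j|)+O(e^{-\lambda s_j}).
\]
So $e^{\lambda s_j}t_j$ is bounded. By \eqref{eq:bounded}, $\delta_{s_j}(m(t_j))$ is bounded, and hence so is $\delta_{s_j}(n(x_j))$. Thus $x_j$ follows $0$.
\end{proof}

In many orbits no hypothesis on the degree is needed.

\begin{coro}\label{coro:even}
Suppose that $2H/\lambda$ is not the neutral element of an $\sltwo$-triple for any $\lambda>\mu_0$. Then a smooth Jordan curve in $G\xi_H$ is spanned by a minimal surface if and only if it has degree $\mu_0$ and is balanced at every point.
\end{coro}

\begin{proof}
The set where the degree exceeds $\mu_0$ is open and contains no balanced point. For a fillable curve it is empty by Theorem \ref{theo:obstruction}, so Theorem \ref{theo:main} applies.
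\end{proof}

\subsection{Examples}

In real hyperbolic space every smooth curve is balanced, in agreement with \cite{Anderson}. In $\HH^2\times\RR$ the only Dynkin direction is horizontal, and its orbit is the equator of \cite{KM}. Here are some further cases.

\begin{exem}
Let $X$ be a product of $k$ hyperbolic planes, of curvatures $-a_1^2,\dots,-a_k^2$. A point of the open stratum has a type $H=(H_1,\dots,H_k)$ with all $H_i>0$, and a flag in the torus $(\partial\HH^2)^k$. The eigenvalues of $\ad H$ on $\fn$ are the numbers $-a_iH_i$. A symbol is balanced exactly when it has a nonzero component in every factor, which forces these eigenvalues to be equal.

Hence an admissible Jordan curve in the open stratum is spanned by a minimal surface if and only if its type is constant and proportional to $(1/a_1,\dots,1/a_k)$, and each of its $k$ projections to $\partial\HH^2$ is a local diffeomorphism. For $k=2$, this answers the question in \cite[Problem 3]{KM} about the geodesic boundary, for spanning surfaces and such curves.

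The surfaces of Theorem \ref{theo:existence} also converge to the corresponding curve of the torus in the product compactification. In particular, the graph of any smooth diffeomorphism of the circle bounds a minimal disk in a product of two hyperbolic planes, whatever their curvatures.
\end{exem}

\begin{exem}
Let $X=\mathrm{SL}(d,\RR)/\mathrm{SO}(d)$. The types form a family of dimension $d-2$. The Dynkin directions come from the partitions $d=d_1+\dots+d_k$ with some $d_i>1$. They are the normalized diagonal matrices with entries $d_i-1,d_i-3,\dots,1-d_i$, arranged in decreasing order.

If $H$ has two distinct eigenvalues, then $G\xi_H$ is a Grassmannian of $p$-planes $V\subset\RR^d$. The degree is then automatically constant, and the symbol is the velocity $V'\in\mathrm{Hom}(V,\RR^d/V)$. A smooth Jordan curve in this orbit is spanned by a minimal surface if and only if $d=2p$ and $V'$ is everywhere invertible.
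\end{exem}

\begin{exem}\label{exem:frenet}
In the same space, let $H$ be proportional to $(d-1,d-3,\dots,1-d)$, so that $G\xi_H$ is the manifold of complete flags $V_1\subset\dots\subset V_{d-1}$. A curve has degree $\mu_0$ when $V_i'\subset V_{i+1}$ for all $i$. It is then balanced exactly when no $V_i$ has vanishing derivative, that is, when it is the curve of osculating flags of a nondegenerate curve in $\RR\mathrm P^{d-1}$. Every Jordan curve of this kind bounds a minimal disk, with no global convexity assumption.

For $d=4$ this is the only Dynkin direction in the open chamber, and Corollary \ref{coro:even} applies to it. So these osculating flag curves, placed in the direction $(3,1,-1,-3)$, are the only admissible Jordan curves in the open stratum of $\mathrm{SL}(4,\RR)/\mathrm{SO}(4)$ which are spanned by minimal surfaces.

For $d=3$, the partitions $3$ and $2+1$ give the same direction $(1,0,-1)$. Its orbit contains a second family of balanced curves, of degree $2\mu_0$, namely all those which are everywhere transverse to the contact structure of the flag manifold.
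\end{exem}

\section{Open questions}

\subsection{Other curves}

Theorem \ref{theo:obstruction} constrains curves whose degree jumps, but our construction does not fill them, since no single totally geodesic plane models the surface near a jump. The simplest case of higher rank is the last one in Example \ref{exem:frenet}.

\begin{prob}
Which tangencies with the contact structure can occur on a curve of flags spanned by a minimal surface in $\mathrm{SL}(3,\RR)/\mathrm{SO}(3)$?
\end{prob}

The classification in \cite{KM} includes curves made of equatorial arcs and Weyl chambers. Such concatenations make sense in any rank.

\begin{prob}
Which Jordan curves made of balanced arcs and Tits geodesics are spanned by minimal surfaces?
\end{prob}

\subsection{Higher-dimensional boundaries}

For a submanifold of $G\xi_H$, the symbol at a generic point is a graded subalgebra of $\fn$. In dimension one, Lemma \ref{lemm:algebra} can be read as saying that a symbol is balanced when it is semistable for the action of $L$, twisted by the character dual to $H$. This formulation extends to subalgebras through the Pl\"ucker embedding, although the corresponding models are no longer totally geodesic in general.

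\begin{prob}
Is a smooth closed submanifold of $G\xi_H$, whose symbols have constant graded dimensions, the boundary of an area-minimizing variety exactly when all its symbols are semistable?
\end{prob}

\end{document}
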